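\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bb}{\mathsf{b}}

\begin{document}

\title{Curvature effects to all orders:\\ correlators of spectral determinants of quantum graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the energy average of a product of any even number of spectral determinants of a regular quantum graph without back-scattering. For almost every large graph of fixed degree, and in each of the three Dyson classes, we prove that the complete sum over correlated pseudo-orbits is given by the sigma model integral with its curved measure. The prefactor is the Keating--Snaith constant times an Euler product over the short periodic orbits of the individual graph. No expansion in the inverse energy difference is made. For these systems this proves, to all orders and for any even number of determinants, the agreement with random matrix theory that Waltner, Heusler, Urbina and Richter found semiclassically for two determinants at first order. The main tool is a sharp H\"older-type inequality for fermionic Gaussian states.
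\end{abstract}

\section{Introduction}

According to the Bohigas--Giannoni--Schmit conjecture \cite{BGS}, the spectrum of a single chaotic quantum system fluctuates as random matrix theory (RMT) predicts. Semiclassical theory traces this to correlations between periodic orbits. Berry's diagonal approximation \cite{Berry} gives the leading term, and the orbit pairs of Sieber and Richter \cite{SR} give the first correction. Encounters between orbits and pseudo-orbits then yield the whole two-level correlator \cite{Heusler} and expansions of higher correlation functions \cite{MN}.

Products of spectral determinants are more delicate than the ratios that generate level correlations. The two-point correlator was treated in diagonal approximation in \cite{KKS,KM}. Waltner, Heusler, Urbina and Richter \cite{WHUR} showed that the usual encounter rules give a wrong first correction to it. The error is cancelled by encounters that wind around a short periodic orbit, and these correspond to the curvature of the measure in the sigma model. Their calculation covers two determinants and the first order in the inverse energy difference, and it leaves the prefactor aside. They expected the same difficulty for all products of determinants.

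Later work concentrated on quantum graphs \cite{KS}, where the pseudo-orbit expansion is finite and exact \cite{BHJ,HH}. Tanner \cite{Tanner} had obtained a system-dependent prefactor for two determinants from the diagonal approximation. Field-theoretical treatments of maps and graphs \cite{NZ,GA} rely on saddle point approximations that are not controlled; see the review \cite{BG}. Recently Maltsev and Osman \cite{MO} proved the RMT variance of linear statistics for random regular equi-transmitting graphs, on scales much larger than the level spacing. Bulk universality is now known for adjacency matrices of random regular graphs \cite{HHW}. That result concerns a different operator, and convergence of local statistics does not control moments of determinants.

In this paper we sum all pseudo-orbit correlations rigorously for the following graphs. There are $V$ vertices with $d$ numbered ports each, where $d$ is fixed and $N=dV$ is even. A perfect matching $\Pi$ of the $N$ ports defines the bonds. The symbols $\mathbb{P}$ and $\EE$ refer to a uniform choice of $\Pi$. Let $L_p$ be the length of the bond at port $p$ and $\cL=\sum_pL_p$. The $N/2$ bond lengths are rationally independent.

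To treat the three Dyson classes together we give the waves two components. Each vertex scatters with the same unitary matrix $S$, made of $2\times2$ blocks $S_{ij}$, $1\le i,j\le d$, such that
\begin{equation}\label{S}
S_{ji}=\varepsilon S_{ij}^T\varepsilon^{-1},\qquad S_{ii}=0,\qquad s:=\max_{i,j}\|S_{ij}\|<1,\qquad
\varepsilon=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
Thus there is no back-scattering and no perfect transmission. With $U(\kappa)=(1_V\otimes S)(\Pi e^{i\kappa L}\otimes1_2)$, the function $\det(1-U(\kappa))$ is the square of a polynomial $\zeta$ in the $e^{i\kappa L_p}$ with constant term $1$. A spinless graph with vertex matrix $\sigma\in U(d)$ is the case $S_{ij}=\mathrm{diag}(\sigma_{ij},\sigma_{ji})$, and then $\zeta$ is its usual secular determinant. All equi-transmitting matrices \cite{HSW} are admissible. Up to a spin rotation there are three cases:
\begin{itemize}
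\item $\beta=1$: all $S_{ij}$ are scalar (spinless, $\sigma=\sigma^T$);
\item $\beta=2$: all $S_{ij}$ are diagonal, but not all are scalar (spinless, $\sigma\ne\sigma^T$);
\item $\beta=4$: the $S_{ij}$ have no common eigenvector.
\end{itemize}

The spectral determinant is $\Delta(\kappa)=e^{-i\kappa\cL/2}\zeta(\kappa)$, multiplied by a constant phase that makes it real. Its zeros have mean spacing $2\pi/\cL$. We consider
\begin{equation}\label{C}
C(e)=\lim_{K\to\infty}\frac1K\int_0^Kd\kappa\prod_{a=1}^{2k}\Delta\Bigl(\kappa+\frac{2\pi e_a}{\cL}\Bigr),\qquad e\in\CC^{2k}.
\end{equation}
This is an energy average for one fixed graph.

Let $\mathbb{K}=\mathbb{H},\CC,\RR$ for $\beta=1,2,4$. Let $\mu$ be the invariant probability measure on the matrices $Q=2P-1$, where $P$ projects onto a $k$-dimensional subspace of $\mathbb{K}^{2k}$. The normalized RMT correlator is \cite{RMT}
\begin{equation}\label{RMT}
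C^{\rm RMT}(e)=\int d\mu(Q)\,\exp\Bigl(i\pi\sum_ae_aQ_{aa}\Bigr).
\end{equation}
The $2k$th moment in the circular ensembles grows like $gN^\nu$ \cite{KSn}, where
\begin{equation}\label{g}
\nu=\frac{2k^2}{\beta},\qquad g=\prod_{j=1}^k\frac{\Gamma(2j/\beta)}{\Gamma(2(k+j)/\beta)}.
\end{equation}
Finally, let $c$ be an unoriented cycle of the graph with $|c|$ bonds, loops and double bonds included. Let $S_c$ be the ordered product of the blocks met along $c$, and put
\begin{equation}\label{Euler}
Z_c=\int_0^{2\pi}\frac{d\varphi}{2\pi}\,\bigl|\det(1-e^{i\varphi}S_c)\bigr|^{2k}\ge1,\qquad
\cZ_R=\exp\Bigl(-\nu\sum_{r=1}^R\frac1r\Bigr)\prod_{|c|\le R}Z_c .
\end{equation}

\begin{theorem}
Fix $S$ as in \eqref{S}, an integer $k\ge1$, and constants $c_0>1$, $\eta>0$. Then
\begin{equation}\label{main}
\lim_{R\to\infty}\limsup_{V\to\infty}\;\mathbb{P}\Bigl(\sup\Bigl|\frac{C(e)}{gN^{\nu}\cZ_R}-C^{\rm RMT}(e)\Bigr|>\eta\Bigr)=0 .
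\end{equation}
The supremum runs over all $e$ with $|e_a|\le c_0$ and all rationally independent lengths with $L_p\le c_0\cL/N$. In particular $\sup|C(e)/C(0)-C^{\rm RMT}(e)|\to0$ in probability. Both statements remain true if the graph is conditioned to be simple.
\end{theorem}

In Sec.~2 we turn the pseudo-orbit sum into an integral over a sphere of fixed dimension. The inequality that controls this integral is proved in Sec.~3, and in Sec.~4 the sigma model manifold emerges as the set on which it is saturated. Section 5 passes to individual graphs and completes the proof. In Sec.~6 we compare with \cite{WHUR} and other former results.

\section{Exact summation of the pseudo-orbits}

Attach two Grassmann generators $\theta_p=(\theta_{p1},\theta_{p2})$ to each port. We use the bilinear form $(\cdot,\cdot)$ and the Hermitian product $\langle\cdot,\cdot\rangle$ for which the ordered monomials $\theta_I$ are orthonormal. For antisymmetric $A$ let
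\[
\Theta_A=\exp\bigl(\tfrac12\theta^TA\theta\bigr)=\sum_I\Pf(A_I)\,\theta_I .
\]
The standard Pfaffian identity is $(\Theta_A,\Theta_{A'})^2=\det(1-AA')$. By \eqref{S}, the unitary matrix $A$ with blocks $A_{ij}=S_{ij}\varepsilon^{-1}$ is antisymmetric. So is $A'=\Pi e^{i\kappa L}\otimes\varepsilon$. Hence
\begin{equation}\label{zeta}
\zeta=\Bigl(\prod_{\rm vertices}\Theta_A,\ \prod_{{\rm bonds}\ pp'}\exp\bigl(z\,\theta_p^T\varepsilon\theta_{p'}\bigr)\Bigr),\qquad z=e^{i\kappa L_p}.
\end{equation}
This is the pseudo-orbit expansion, grouped according to the bonds visited.

We need the Berezin--Fourier transform $\cF$ with kernel $\exp(i\theta'\cdot\theta)$. It acts on each port as the unitary map
\[
1\leftrightarrow\theta_1\theta_2,\qquad\theta_1\mapsto i\theta_2,\qquad\theta_2\mapsto-i\theta_1 ,
\]
and $(\bar\cF x,\cF y)=(x,y)$. For unitary antisymmetric $A$ we have $A^{-1}=-\bar A$, so Gaussian integration gives
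\begin{equation}\label{F}
\cF\Theta_A=\bar\cF\Theta_A=\Pf(A)\,\Theta_{\bar A}.
\end{equation}
The Pfaffian of one bond is $-z^2$. Therefore $\zeta=\bar\zeta\,(\Pf A)^V\prod_{\rm bonds}(-z^2)$, and $\Delta$ is $\zeta$ divided by a square root of this phase.

For the product \eqref{C} we use $2k$ flavours $\theta^a$. By rational independence the energy average extracts the constant term in each $z$. At $e=0$ a bond contributes the constant term of $(-z^2)^{-k}\exp(z\sum_a\theta_p^{aT}\varepsilon\theta^a_{p'})$. This is
\[
\sum_{|I|=|I'|=2k}\det(\varepsilon_{II'})\,\theta_{p,I}\,\theta_{p',I'} ,
\]
where $2\times2$ matrices act on $\CC^{4k}=\CC^2\otimes\CC^{2k}$ through the first factor. Each port thus carries the space $W=\Lambda^{2k}\CC^{4k}$, and each bond carries the real symmetric orthogonal matrix $\bb=\Lambda^{2k}\varepsilon$. Each vertex carries the multilinear form
\begin{equation}\label{T}
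T(\psi_1,\dots,\psi_d)=(\Pf A)^{-k}\bigl(\Theta_{A\otimes1_{2k}},\,\psi_1\cdots\psi_d\bigr),\qquad\psi_i\in W .
\end{equation}
All elements of $W$ are even, so no further signs occur.

Let $q_a+1$ count the generators of flavour $a$ at a port, so that $\|q_a\|=1$. We distribute the offsets $e_a$ and the factor $\exp(-i\pi\sum_ae_a)$ over the ports. Then $C(e)$ is the contraction of the tensors $T$ and $\bb$ along the graph, with
\begin{equation}\label{ins}
\exp\Bigl(i\pi w_p\sum_ae_aq_a\Bigr),\qquad w_p=L_p/\cL,\qquad\sum_pw_p=1,
\end{equation}
inserted at port $p$.

The mean over $\Pi$ is an instance of Wick's theorem, as in the enumeration of graphs \cite{BIZ}. Let $W_\RR=\{\psi\in W:\bb\bar\psi=\psi\}$, a real Euclidean space of dimension $n=\binom{4k}{2k}$. A standard Gaussian vector in $W_\RR$ has covariance $\EE\,\psi\psi^T=\bb$. So the sum over all matchings is the Gaussian mean of the product of the vertex tensors, with $\psi$ at every port.

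Write $T(\psi)=T(\psi,\dots,\psi)$. We allow $r$ exceptional vertices, which may carry inserted operators and may be joined to each other by prescribed bonds. Let $\Psi(\psi)$ be their contraction with $\psi$ at each free port. Let $N'$ be the total number of ports that remain to be matched. Dividing by $(N'-1)!!$ and integrating over the radius, we find that the conditional mean of the contraction is exactly
\begin{equation}\label{sphere}
\gamma_{N'}\int_{\|\psi\|=1}T(\psi)^{V-r}\,\Psi(\psi)\,d\psi,\qquad
\gamma_N=\frac{\sqrt\pi\,\Gamma(\frac{N+n}2)}{2\pi^{n/2}\,\Gamma(\frac{N+1}2)}\sim\frac12\Bigl(\frac N{2\pi}\Bigr)^{(n-1)/2}.
\end{equation}
Here $d\psi$ is surface measure, and the integrand is even. The same formula gives the mean of one contraction times the complex conjugate of another. One replaces $W_\RR$, $\bb$, $T$, $n$ by $W_\RR\otimes W_\RR$, $\bb\otimes\bb$, $T\otimes\bar T$, $n^2$.

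\section{An inequality for the vertex}

To evaluate \eqref{sphere} we need the global maxima of $|T|$ and of $|T\otimes\bar T|$. We begin with a simple estimate.

\begin{lemma}\label{block}
Let $X=(X_{ij})$ be a block matrix with $\|X\|\le1$ and all $\|X_{ij}\|\le s$. For $r\ge2$ the block matrix $X^{(r)}=(\Lambda^rX_{ij})$ has norm at most $s^{r-2}$.
\end{lemma}

\begin{proof}
It is a compression of $(X_{ij}^{\otimes r})$. Letting $X_{ij}^\dagger$ act on the first factor and $X_{ij}$ on the second,
\[
\Bigl|\sum_{i,j}\langle x_i,X_{ij}^{\otimes r}y_j\rangle\Bigr|\le s^{r-2}\sum_{i,j}\|(X_{ij}^\dagger\otimes1)x_i\|\,\|(1\otimes X_{ij}\otimes1)y_j\| .
\]
Now use Cauchy--Schwarz with $\sum_jX_{ij}X_{ij}^\dagger\le1$ and $\sum_iX_{ij}^\dagger X_{ij}\le1$.
\end{proof}

The next lemma is a fermionic counterpart, with exponent two, of the Gaussian H\"older inequality of Chen, Dafnis and Paouris \cite{CDP}. Carlen and Lieb \cite{CL} proved Brascamp--Lieb inequalities for the trace on a Clifford algebra, whereas we need a correlated state. Step 2 below is modelled on the quadratic form that appears in heat flow proofs of such inequalities \cite{CLL}.

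\begin{lemma}\label{holder}
Let $d$ ports carry finitely many generators each. Let $A$ be any antisymmetric matrix with $\|A\|\le1$ and zero diagonal blocks. Let $\psi_i$ be even unit vectors in the Grassmann algebras of the ports.
\begin{enumerate}
\item[(i)] $|(\Theta_A,\psi_1\cdots\psi_d)|\le1$.
\item[(ii)] Suppose that equality holds, that all $\|A_{ij}\|<1$, and that all $\psi_i$ have nonzero constant terms. Then each $\psi_i$ is a multiple of the exponential of a quadratic form.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: operator form.} Introduce an annihilation operator $c_\alpha$ for each generator. Let $\tau$ be the normalized trace and $\|O\|_2^2=\tau(O^\dagger O)$. Let $\rho$ be the quasi-free state \cite{Araki} with
\[
\rho(c_\alpha c_{\alpha'})=\tfrac12A_{\alpha\alpha'},\qquad\rho(c_\alpha^\dagger c_{\alpha'})=\tfrac12\delta_{\alpha\alpha'} .
\]
For Majorana operators $\gamma_\mu$, each belonging to one port and with $\gamma_\mu^2=1$, this reads $\rho(\gamma_\mu\gamma_{\mu'})=(1+K)_{\mu\mu'}$. The matrix $K$ is Hermitian and antisymmetric, with $\|K\|=\|A\|$ and $\|K_{ij}\|=\|A_{ij}\|$. The state exists since $\|K\|\le1$, and it is faithful if $\|K\|<1$.

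Put $O_i=\psi_i(\sqrt2c)$. Then $\|O_i\|_2=1$, and Wick's theorem gives $(\Theta_A,\psi_1\cdots\psi_d)=\rho(O_1\cdots O_d)$. Let $\omega$ be the maximum of $|\rho(O_1\cdots O_d)|$ over all even operators $O_i$ of the ports with $\|O_i\|_2=1$. An even operator commutes with all operators of the other ports, and $|\rho(O)|^2\le\rho(|O|)\rho(|O^\dagger|)$. Hence if the $O_i$ attain $\omega$, so do the positive operators $f_i=|O_i|$.

Let $F=f_1\cdots f_d$, and let $F_i$, $F_{ij}$ be this product with the indicated factors omitted. The functional $O\mapsto\rho(OF_i)$ has norm $\omega$ and attains it at $f_i$. Therefore
\begin{equation}\label{EL}
\rho(OF_i)=\omega\,\tau(f_iO)\qquad\text{for all even $O$ of port $i$.}
\end{equation}
If $\rho$ is faithful, then taking for $O$ the projector onto $\ker f_i$ shows that $f_i$ is invertible. Steps 2 and 3 apply to any positive invertible maximizer.

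\emph{Step 2: two positive forms.} Let $\mathcal H$ be the direct sum of the odd parts of the port algebras, with $\langle u,v\rangle=\sum_i\tau(u_i^\dagger v_i)$. Define operators $\delta$ and $H$ on $\mathcal H$ by
\[
(\delta u)_i=f_iu_if_i^{-1},\qquad\langle u,Hv\rangle=\omega^{-1}\sum_{i\ne j}\rho(u_i^\dagger v_jF_{ij}).
\]
Then $\delta$ is block diagonal and positive definite, and $H$ is Hermitian with zero diagonal blocks. Put $x=\sum_if_i^{-1}u_i$ and $y=\sum_iu_if_i^{-1}$. Odd operators of different ports anticommute, so \eqref{EL} gives
\begin{equation}\label{pos}
\rho(x^\dagger Fx)=\omega\langle u,(\delta^{-1}+H)u\rangle,\qquad\rho(yFy^\dagger)=\omega\langle u,(\delta-H)u\rangle .
\end{equation}
Both forms are nonnegative, and the two operators add up to $\Omega=\delta+\delta^{-1}$. Consequently
\begin{equation}\label{Y}
Y:=(\delta^{-1}+H)\,\Omega^{-1}(\delta-H)=(\delta-H)\,\Omega^{-1}(\delta^{-1}+H)\ge0 .
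\end{equation}
For block diagonal $X$ let $\Phi(X)=\Diag(HXH)$, where $\Diag$ keeps the diagonal blocks. Then
\[
\Omega^{-1}-\Phi(\Omega^{-1})=\Diag Y\ge0 .
\]
As $\Phi$ preserves positivity and $\Omega^{-1}>0$, the powers of $\Phi$ are bounded. As $\Phi$ is also self-adjoint for the Hilbert--Schmidt product, its norm for this product is at most $1$.

\emph{Step 3: integration by parts.} Let $\partial_\mu$ be the odd derivation with $\partial_\mu\gamma_{\mu'}=\delta_{\mu\mu'}$. For even $f$ one has $\partial_\mu f=\frac12(\gamma_\mu f-f\gamma_\mu)$, and $\gamma_\mu\partial_\mu f$ is the part of $f$ that contains $\gamma_\mu$. For $\mu$ in port $i$ let $D_\mu=\partial_\mu f_i\in\mathcal H$, an anti-Hermitian operator. Wick's theorem states that
\[
\rho(\gamma_\mu O)=\sum_{\mu'}(1+K)_{\mu\mu'}\,\rho(\partial_{\mu'}O).
\]
Take $O=\partial_\mu F$, and use \eqref{EL} on the left and $\partial_\mu^2=0$ on the right. This gives
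\[
\|D_\mu\|^2=\sum_{\mu'}K_{\mu\mu'}\langle D_\mu,HD_{\mu'}\rangle .
\]
Let $D$ be the matrix with columns $D_\mu$. Its polar decomposition is $D=XU_0$, where $X=(DD^\dagger)^{1/2}$ is block diagonal. The Hermitian matrix $K'=U_0K^TU_0^\dagger$ has norm at most $\|A\|$. Summing over $\mu$ and applying Cauchy--Schwarz to $X^{1/2}HX^{1/2}$ and $X^{1/2}K'X^{1/2}$, we obtain
\begin{equation}\label{chain}
\tr X^2=\tr(HXK'X)\le\bigl(\tr X\Phi(X)\bigr)^{1/2}\,\|A\|\,(\tr X^2)^{1/2}\le\|A\|\tr X^2 .
\end{equation}
If $\|A\|<1$, then $X=0$. All $f_i$ then equal $1$, and $\omega=1$. By continuity $\omega=1$ also for $\|A\|=1$. This proves (i).

\emph{Step 4: equality.} In case (ii) each $O_i$ is a nonzero constant plus a nilpotent operator. So $f_i=|O_i|$ is an invertible maximizer. From \eqref{chain} we get $\tr X\Phi(X)\ge\tr X^2$, and hence $\Phi(X)=X$. It follows that
\[
\tr XY=\tr X\bigl(\Omega^{-1}-\Phi(\Omega^{-1})\bigr)=0 .
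\]
Thus $YX=0$, and so $YD_\mu=0$ for every $\mu$.

Fix $\mu$ in port $i$. By \eqref{Y}, the vectors $v=\Omega^{-1}(\delta-H)D_\mu$ and $v'=\Omega^{-1}(\delta^{-1}+H)D_\mu$ are null vectors of the first and of the second form in \eqref{pos}. Put $x_j=f_j^{-1}v_j$ and $y_j=v_j'f_j^{-1}$. Since $F$ is positive definite, their sums satisfy $\rho(x^\dagger x)=\rho(yy^\dagger)=0$.

Let $x^{[r]}\in\mathcal H$ be the part of $(x_j)$ of degree $r$ in the Majorana operators. Wick's theorem gives
\[
\rho(x^\dagger x)=\sum_{r\ \rm odd}\bigl\langle x^{[r]},(1+K^{(r)})x^{[r]}\bigr\rangle .
\]
The term $r=1$ is nonnegative, and by Lemma \ref{block} the other forms are positive definite. Hence $x_i$ lies in the linear span $\mathfrak l_i$ of the Majorana operators of port $i$. The same holds for $y_i$.

We can compute these two operators. The diagonal blocks of $H$ vanish, and
\[
2D_\mu=f_i\,(\delta^{-1}-1)\gamma_\mu=\bigl((1-\delta)\gamma_\mu\bigr)f_i .
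\]
Therefore
\[
2x_i=\delta\,\phi(\delta)\gamma_\mu,\qquad2y_i=\phi(\delta)\gamma_\mu,\qquad\phi(t)=\frac{1-t}{1+t^2}.
\]
So $\mathfrak l_i$ is invariant under $\phi(\delta)$ and $\delta\phi(\delta)$. The pair $(\phi(t),t\phi(t))$ determines $t>0$. Thus $\delta$ is a polynomial in these two operators, and it preserves $\mathfrak l_i$ too.

Write $O_i=\mathrm{const}\cdot e^{w}$, with $w$ an even polynomial in the annihilation operators. Since $O_i$ commutes with $c_\alpha$,
\[
\mathfrak l_i\ni\delta^2c_\alpha=O_i^\dagger c_\alpha(O_i^\dagger)^{-1}=c_\alpha+[w^\dagger,c_\alpha].
\]
All first derivatives of $w$ are therefore linear, and $w$ is quadratic.
\end{proof}

Elements of $W$ have no constant term, so we need a variant of (ii).

\begin{lemma}\label{slater}
Let $A$ be unitary and antisymmetric, with zero diagonal blocks and all $\|A_{ij}\|<1$. If unit vectors $\psi_i$ of definite even degree give equality in Lemma \ref{holder}(i), then each $\psi_i$ is a Slater determinant.
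\end{lemma}

\begin{proof}
Regard the Grassmann algebra as a Fock space, with $m_i$ modes at port $i$ and $m=\sum_im_i$. In a suitable basis $\Theta_{\bar A}$ is a product of $m/2$ factors $1+\theta\theta'$. So its squared norm is $2^{m/2}$, and it defines a quasi-free state $\rho$ of the kind used in Step 1, with $\pm\bar A$ in place of $A$. Let $K$ be the Majorana covariance of this state.

The even operators $O_i=2^{m_i/2}|\psi_i\rangle\langle\psi_i|$ satisfy $\|O_i\|_2=1$, $\tau(O_i)\ne0$ and
\[
\rho(O_1\cdots O_d)=|(\Theta_A,\psi_1\cdots\psi_d)|^2=1 .
\]
Expand $O_i$ in ordered Majorana monomials and replace these by Grassmann monomials. This gives even unit vectors $\hat O_i$ with nonzero constant terms, and $(\Theta_K,\hat O_1\cdots\hat O_d)=1$ by Wick's theorem.

By Lemma \ref{holder}(ii), applied to $K$, each $\hat O_i$ is Gaussian. Its coefficients are, up to a common factor, the complex conjugates of the expectation values of Majorana monomials in $\psi_i$. These expectation values therefore obey Wick's rule. If $P$ is the one-particle density matrix of $\psi_i$, the variance of the particle number is then $\tr P(1-P)$. The variance is zero, so $P$ is a projector.
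\end{proof}

\section{Field-theoretical calculation: the curved manifold}

\subsection{The maxima}

Let $\mathfrak A$ be the algebra generated by the blocks $S_{ij}$. For $\beta=1,2,4$ it consists of the scalar, the diagonal and all $2\times2$ matrices. It is closed under transposition and complex conjugation, and its commutant has dimension $4/\beta$.

Let $G$ be the group of unitary maps of $\CC^{4k}$ that commute with $\mathfrak A$ and with the antilinear map $jx=\varepsilon\bar x$. This is the unitary group of $\mathbb K^{2k}$, that is, $Sp(2k)$, $U(2k)$ or $O(2k)$. Each $u\in G$ satisfies $u\varepsilon u^T=\varepsilon$ and $u^TA_{ij}u=A_{ij}$. So $G$ preserves $\bb$, $W_\RR$, $T$ and $\bar T$.

The vector $\psi_0=\prod_{a>k}\theta^a_1\theta^a_2$ lies in $W_\RR$, and $T(\psi_0)=\bar T(\psi_0)=1$. Let $\cM=G\psi_0$. Its points are the Slater determinants of the $2k$-dimensional subspaces $E\subset\CC^{4k}$ that are invariant under $j$ and $\mathfrak A$. These subspaces correspond to the $k$-dimensional subspaces of $\mathbb K^{2k}$, and the stabilizer of $E$ fixes its Slater determinant. Thus $\cM$ is the manifold in \eqref{RMT}. It has dimension $2\nu$, and $\langle\psi,q_a\psi\rangle=Q_{aa}$ on it.

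\begin{lemma}\label{max}
On the unit sphere of $W_\RR$ one has $|T|\le1$, with equality exactly on $\pm\cM$. On that of $W_\RR\otimes W_\RR$ one has $|T\otimes\bar T|\le1$, with equality exactly at the points $\pm\psi\otimes\psi'$ with $\psi,\psi'\in\cM$.
\end{lemma}

\begin{proof}
Up to a phase, both forms are covered by Lemmas \ref{holder} and \ref{slater}. The matrices are $A\otimes1_{2k}$ and $(A\oplus\bar A)\otimes1_{2k}$. So both forms are bounded by $1$, and a maximizer $\psi$ is the Slater determinant of a subspace $E$. In the second case $\psi$ has definite degree in each copy of $\CC^{4k}$. Then $E$ is invariant under relative phase rotations of the copies and splits as $E_1\oplus E_2$. It therefore suffices to treat one copy.

The condition $\psi\in W_\RR$ gives $\varepsilon\bar E=E$. Let $v$ be an isometry onto $\CC^d\otimes E$. Then $|T(\psi)|=|\Pf(v^T(A\otimes1)v)|$. This equals $1$ only if the compression is unitary, that is, only if $A_{ij}E\subset\bar E$ for all $i,j$. Hence $S_{ij}\bar E\subset\bar E$, and $E$ is invariant under $\mathfrak A$. The argument for $\bar T$ is the same.
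\end{proof}

For $\psi\in\cM$, the form $T$ with $\psi$ in all arguments but one is a functional of norm at most $1$ that takes the value $1$ at $\psi$. Hence, in any position,
\begin{equation}\label{linear}
T(\psi,\dots,\chi,\dots,\psi)=\langle\psi,\chi\rangle ,
\end{equation}
and likewise for $\bar T$.

We also need the volume of $\cM$. Parameterize the subspaces of $\mathbb K^{2k}$ as the column spans of $\binom B1$ with $B\in\mathbb K^{k\times k}$. The invariant metric that equals $\sum|dB_{aa'}|^2$ at $B=0$ has the standard volume element and total volume
\begin{equation}\label{vol}
\det(1+B^\dagger B)^{-4k/\beta}\,dB,\qquad\int\det(1+B^\dagger B)^{-4k/\beta}\,dB=\pi^\nu g .
\end{equation}
For quaternions, $\det$ is the product of the $k$ real eigenvalues. The metric induced from $W_\RR$ is twice this one, because in $\CC^{4k}$ the matrix $B$ is represented by a complex $2k\times2k$ matrix of squared norm $2\sum|B_{aa'}|^2$. Thus $\mathrm{vol}\,\cM=(2\pi)^\nu g$.

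\subsection{The fluctuations}

By symmetry it is enough to expand at $\psi_0$. For $\chi\in W_\RR$ orthogonal to $\psi_0$, Eq.~\eqref{linear} shows that there is no linear term:
\begin{equation}\label{expand}
\log T\Bigl(\frac{\psi_0+\chi}{\|\psi_0+\chi\|}\Bigr)=-\frac d2\,\chi^T(1-h)\chi+O(\|\chi\|^3).
\end{equation}
Here $\chi$ is written in an orthonormal basis of $W_\RR$. The complex symmetric matrix $h$ is $d^{-1}$ times the sum, over $i\ne j$, of the bilinear forms obtained from $T$ by putting $\psi_0$ at all ports except $i$ and $j$.

To compute $h$, apply $\cF$ to the flavours $a>k$ on the bonds and $\bar\cF$ to these flavours on the vertices. By \eqref{F} this cancels the factors $(\Pf A)^{-k}$ and $(-z^2)^{-k}$, and it replaces $A,z$ by $\bar A,\bar z$ for these flavours. The vector $\psi_0$ becomes $1$. The space $W$ becomes the span $W'$ of the monomials that contain equally many generators with $a\le k$ and with $a>k$.

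In degree $r$ the bond matrix is now $(-1)^{r/2}\Lambda^r\varepsilon$. The vertex with $1$ at all ports except $i,j$ is $(-1)^{r/2}\Lambda^r(A_{ij}^{\oplus k}\oplus\bar A_{ij}^{\oplus k})$. Their product is
\begin{equation}\label{M}
M_{ij}=\Lambda\bigl(S_{ij}^{\oplus k}\oplus\bar S_{ij}^{\oplus k}\bigr)\big|_{W'} .
\end{equation}
If the columns of $w$ are an orthonormal basis of the real space, then $w$ is unitary and $ww^T$ is the bond matrix. It follows that $h$ is unitarily equivalent to $d^{-1}\sum_{i,j}M_{ij}$ on $W'\ominus\CC1$.

By Lemma \ref{block}, $h$ is a contraction, and its norm in degrees $r\ge4$ is at most $s^2$. In degree two it consists of $k^2$ copies of the map $\mathcal E(Y)=d^{-1}\sum_{i,j}S_{ij}YS_{ij}^\dagger$ on $2\times2$ matrices. Unitarity of $S$ gives
\[
\sum_{i,j}\|S_{ij}Y-YS_{ij}\|^2=2d\bigl(\|Y\|^2-\mathrm{Re}\,\langle Y,\mathcal E(Y)\rangle\bigr)
\]
in the Hilbert--Schmidt norm. So the fixed points of $\mathcal E$ form the commutant of $\mathfrak A$, and the fixed space of $h$ has dimension $4k^2/\beta=2\nu$.

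For real $\chi$, the equality $\mathrm{Re}\,\chi^Th\chi=\|\chi\|^2$ implies $h\chi=\chi$, because $h$ is a contraction. The $2\nu$ tangent directions of $\cM$ satisfy this equality, so they span the fixed space. Hence $h=1_{2\nu}\oplus h_\perp$, and $\mathrm{Re}(1-h_\perp)$ is positive definite on the normal space.

For $T\otimes\bar T$ the corresponding matrix is $h\oplus\bar h\oplus h'$. Here $h'$ is equivalent to $d^{-1}\sum_{i,j}M_{ij}\otimes\bar M_{ij}$ on $(W'\ominus\CC1)^{\otimes2}$. All degrees in this space are at least four, so $\|h'\|\le s^2$. Put
\begin{equation}\label{D}
\mathcal D=\det(1-h_\perp)^{-1/2}=\exp\sum_{r\ge1}\frac{\tr h_\perp^r}{2r},\qquad
\mathcal D'=\det(1-h')^{-1/2}=\exp\sum_{r\ge1}\frac{\tr h'^{\,r}}{2r}.
\end{equation}
The first series converges because $h_\perp$ is a contraction without the eigenvalue $1$.

We now apply Laplace's method to \eqref{sphere}, with $r$ and $\Psi$ fixed. By Lemma \ref{max}, the complement of a tubular neighbourhood of $\pm\cM$ contributes an exponentially small amount. Inside the neighbourhood we rescale the $n-1-2\nu$ normal coordinates by $N^{-1/2}$. By \eqref{expand} the integrand is then dominated by a Gaussian. Since $(N/2\pi)^\nu\,\mathrm{vol}\,\cM=gN^\nu$, the expression \eqref{sphere} equals
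\begin{equation}\label{first}
gN^\nu\Bigl(\mathcal D\int_\cM\Psi\,d\mu+o(1)\Bigr).
\end{equation}
For two copies it equals
\begin{equation}\label{second}
(gN^\nu)^2\Bigl(|\mathcal D|^2\,\mathcal D'\iint\Psi(\psi\otimes\psi')\,d\mu(\psi)\,d\mu(\psi')+o(1)\Bigr).
\end{equation}
With absolute values inside, the two integrals are $O(N^\nu)$ and $O(N^{2\nu})$.

\section{Individual graphs and their short periodic orbits}

\subsection{The energy dependence}

For $\mathbf a=(a_1,\dots,a_r)$ and $\mathbf p=(p_1,\dots,p_r)$, let $C[\mathbf a,\mathbf p]$ be the contraction with $q_{a_l}$ inserted at port $p_l$ for each $l$. It does not depend on the lengths. Let $\mu[\mathbf a]=\int\prod_lQ_{a_la_l}\,d\mu$. Expanding \eqref{ins} and \eqref{RMT}, and using $\sum_pw_p=1$ and $w_p\le c_0/N$, we get
\begin{equation}\label{series}
\sup\bigl|C(e)-C^{\rm RMT}(e)\,C(0)\bigr|\le\sum_{r\ge0}\frac{(\pi c_0^2)^r}{r!}\sum_{\mathbf a}\frac1{N^r}\sum_{\mathbf p}\bigl|C[\mathbf a,\mathbf p]-\mu[\mathbf a]\,C(0)\bigr| .
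\end{equation}

Fix $r$. For all but a fraction $O(1/N)$ of the tuples $\mathbf p$, the ports lie on distinct vertices. For these tuples \eqref{linear} shows that the insertions contribute the factor $\prod_lQ_{a_la_l}$ on $\cM$. Then \eqref{second} gives
\[
\EE\,\bigl|C[\mathbf a,\mathbf p]-\mu[\mathbf a]C(0)\bigr|^2=o(N^{2\nu}),
\]
since each of the two copies contributes $\int(\prod_lQ_{a_la_l}-\mu[\mathbf a])\,d\mu=0$. This is uniform in $\mathbf p$, as only finitely many cases occur.

For arbitrary $r$ and $\mathbf p$, Lemma \ref{holder} bounds each vertex with insertions by $1$. Hence $\EE|C[\mathbf a,\mathbf p]|^2=O(N^{2\nu})$ uniformly for $r\le V/2$. For $r>V/2$ we bound the whole integrand by $1$ and obtain $O(N^{n^2})=O(r^{n^2})$. Dominated convergence in \eqref{series} now yields
\begin{equation}\label{shape}
\EE\sup\bigl|C(e)-C^{\rm RMT}(e)\,C(0)\bigr|=o(N^\nu).
\end{equation}

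\subsection{The prefactor}

The quantity $C(0)\ge0$ fluctuates from graph to graph. We identify its fluctuations with the small subgraph conditioning method of Robinson and Wormald, in the following form due to Janson \cite{Janson}.

\medskip\noindent
\emph{Let $Y_N\ge0$, and let $X_{t,N}$ be countably many nonnegative integer random variables. Let $\lambda_t>0$ and $Z_t>0$ be constants. Assume that}
\begin{enumerate}
\item[(a)] \emph{the $X_{t,N}$ converge jointly to independent Poisson variables $X_t$ with means $\lambda_t$;}
\item[(b)] \emph{$\EE[Y_N\prod_t(X_{t,N})_{m_t}]/\EE Y_N\to\prod_t(\lambda_tZ_t)^{m_t}$ for all finitely supported $(m_t)$, where $(X)_m$ is the falling factorial;}
\item[(c)] \emph{$\EE Y_N^2/(\EE Y_N)^2\to\exp\sum_t\lambda_t(Z_t-1)^2<\infty$.}
\end{enumerate}
\emph{Then $Y_N/\EE Y_N$ converges in distribution, jointly with the $X_{t,N}$, to $\prod_tZ_t^{X_t}e^{-\lambda_t(Z_t-1)}$. This product converges almost surely to a positive limit.}
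\medskip

We take $Y_N=C(0)$. By \eqref{first}, $\EE C(0)\sim gN^\nu\mathcal D$, and in particular $\mathcal D>0$. The type $t$ of a cycle of length $r$ is its sequence $(i_1,j_1),\dots,(i_r,j_r)$ of entry and exit ports, up to rotation and reversal. Let $X_{t,N}$ count the cycles of type $t$, and let $Z_t$ be their common value \eqref{Euler}.

A given sequence can be placed on distinct vertices in about $V^r$ ways, and each placement is present with probability about $N^{-r}$. So each sequence contributes $d^{-r}/2r$ to the limiting mean $\lambda_t$ of its type. In a joint factorial moment the cycles may be taken vertex disjoint. Indeed, a union of distinct cycles that are not disjoint has more bonds than vertices, so the expected number of such collections is $O(1/N)$. This proves (a) by the method of moments.

For (b) we condition on a collection of cycles and use \eqref{first}. For intersecting collections the conditional mean is $O(N^\nu)$, so they are again negligible. For disjoint cycles, $\Psi$ is a product over the cycles and is invariant under $G$. It therefore suffices to evaluate it at $\psi_0$. By \eqref{M}, one cycle gives
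\[
\tr_{W'}\bigl(M_{i_1j_1}\cdots M_{i_rj_r}\bigr)=\tr_{W'}\Lambda\bigl(S_c^{\oplus k}\oplus\bar S_c^{\oplus k}\bigr)=Z_c .
\]
The last equality follows by expanding $\det(1-e^{i\varphi}S_c)^k\det(1-e^{-i\varphi}\bar S_c)^k$ in traces of exterior powers. This proves (b).

The real number $Z_c-1$ is the same trace over $W'\ominus\CC1$. Summing over the sequences of length $r$ gives
\begin{equation}\label{sums}
\sum_{|t|=r}\lambda_t(Z_t-1)=\frac{\tr h^r}{2r}=\frac\nu r+\frac{\tr h_\perp^r}{2r},\qquad
\sum_{|t|=r}\lambda_t(Z_t-1)^2=\frac{\tr h'^{\,r}}{2r}.
\end{equation}
By \eqref{second}, $\EE C(0)^2/(\EE C(0))^2\to\mathcal D'$. So (c) follows from \eqref{D} and \eqref{sums}.

By \eqref{sums}, Janson's product restricted to $|t|\le R$ and evaluated at the $X_{t,N}$ equals
\[
\cZ_R\,\exp\Bigl(-\sum_{r\le R}\frac{\tr h_\perp^r}{2r}\Bigr).
\]
The exponential tends to $1/\mathcal D$ as $R\to\infty$, and this cancels the factor $\mathcal D$ in $\EE C(0)$. The remaining factors of Janson's product tend to $1$. Hence $C(0)/(gN^\nu\cZ_R)\to1$ in probability, as first $V$ and then $R$ tends to infinity.

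For fixed $R$, $\cZ_R$ is bounded below by a positive constant, since $Z_c\ge1$. Together with \eqref{shape} this proves \eqref{main} and the statement about $C(e)/C(0)$. By (a), the probability that the graph is simple stays bounded away from zero, so we may condition on that event. The theorem is proved.\hfill$\square$

\section{Consistency with former results}

\subsection{Approaches involving overlapping encounters}

The average \eqref{C} contains every collection of pseudo-orbits with vanishing length difference, whether or not its encounters overlap. In the coordinates \eqref{vol}, the theorem says that this complete sum, divided by $N^\nu\cZ_R$, tends to
\begin{equation}\label{stereo}
g\,C^{\rm RMT}(e)=\frac{e^{-i\pi\sum_{a\le k}(e_a-e_{a+k})}}{\pi^\nu}\int\frac{dB}{\det(1+B^\dagger B)^{4k/\beta}}\;
\exp\Bigl[2\pi i\,\mathrm{Re}\tr\Bigl(e_+\frac{BB^\dagger}{1+BB^\dagger}-e_-\frac{B^\dagger B}{1+B^\dagger B}\Bigr)\Bigr].
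\end{equation}
Here $e_+=\mathrm{diag}(e_1,\dots,e_k)$ and $e_-=\mathrm{diag}(e_{k+1},\dots,e_{2k})$. The formula is written for real $e$ and extends analytically. For $k=1$ the denominator is the curvature factor of \cite{WHUR}. In our derivation it is the Riemannian volume element of the set on which the vertex inequality is saturated.

Let $e_{aa'}=e_a-e_{a'}$ for $a\le k<a'$, and expand \eqref{stereo} around $B=0$. The Gaussian term is proportional to $\prod(-2\pi ie_{aa'})^{-2/\beta}$, which is the diagonal approximation. In this Gaussian, $|B_{aa'}|^2$ has mean $-1/(i\pi\beta e_{aa'})$. Put $x=\sum_{a\le k<a'}1/(i\pi e_{aa'})$. Wick's theorem gives the first relative corrections
\[
\text{quartic part of the phase:}\quad-\frac{4k+\beta-2}{\beta^2}\,x,\qquad\qquad\text{curvature:}\quad\frac{4k}{\beta^2}\,x .
\]
For $k=1$, $\beta=2$ they are $-x$ and $x$. These are the figure-eight term and the overlapping encounter term of \cite{WHUR}. For $k=1$, $\beta=1$ they are $-4x+x$ and $4x$, again as in \cite{WHUR}, where the single $x$ is the Sieber--Richter contribution. The curvature term is nonzero for every $k$, as was anticipated there.

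For $\beta=2$ the Harish-Chandra--Itzykson--Zuber formula gives
\[
g\,C^{\rm RMT}(e)=\sum_{|I|=k}\frac{\exp\bigl[-i\pi\bigl(\sum_{a\in I}e_a-\sum_{a\notin I}e_a\bigr)\bigr]}{\prod_{a\in I,\,a'\notin I}\bigl(-2\pi i(e_a-e_{a'})\bigr)} .
\]
Each term is a diagonal approximation, for one choice of the $k$ determinants that are complex conjugated. So in the limit all off-diagonal contributions cancel. The cancellation found in \cite{WHUR} is the case of first order and $k=1$.

\subsection{Approaches involving graphs and field theory}

For a symmetric equi-transmitting vertex,
\[
Z_c=\sum_{m=0}^{2k}\binom{2k}{m}^2(d-1)^{-m|c|}.
\]
Thus $\cZ_R$ is a product of local factors of the kind familiar from the arithmetic factor in the Keating--Snaith conjecture \cite{KSn}. Its normalization by $\exp(-\nu\sum1/r)$ corresponds to taking a residue, as in Tanner's prefactor for $k=1$ \cite{Tanner}.

The Fock space description of determinant correlators goes back to Nonnenmacher and Zirnbauer \cite{NZ}, who pointed out the problem of competing saddle points. In the present setting Lemma \ref{max} excludes them. Finite-dimensional Grassmann representations were also used by Afanasiev \cite{Afanasiev} for ensemble averages over sparse Hermitian matrices. Equation \eqref{main} needs no ensemble average: the random choice of $\Pi$ only serves to discard a vanishing fraction of the graphs.

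\section{Conclusions}

For almost all large regular quantum graphs without back-scattering, we have shown that every even product of spectral determinants has the random matrix correlator, in all three Dyson classes. The result holds uniformly in the bond lengths and includes all orders in the inverse energy differences, together with the oscillating terms. It also gives the prefactor, as the Keating--Snaith constant times an Euler product over the cycles of the graph.

The theorem concerns graphs and does not cover Hamiltonian flows. It evaluates the complete pseudo-orbit sum, and it does not assign the higher orders to individual encounter diagrams. Two extensions seem natural. One is to replace typical graphs by explicit ones, under a suitable condition on the classical dynamics. The other is to allow back-scattering, which requires a version of Lemma \ref{holder} with nonzero diagonal blocks.

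\begin{thebibliography}{99}
\bibitem{BGS} O. Bohigas, M. J. Giannoni and C. Schmit, Phys. Rev. Lett. \textbf{52} (1984) 1.
\bibitem{Berry} M. V. Berry, Proc. R. Soc. A \textbf{400} (1985) 229.
\bibitem{SR} M. Sieber and K. Richter, Phys. Scr. \textbf{T90} (2001) 128.
\bibitem{Heusler} S. Heusler, S. M\"uller, A. Altland, P. Braun and F. Haake, Phys. Rev. Lett. \textbf{98} (2007) 044103; S. M\"uller et al., New J. Phys. \textbf{11} (2009) 103025.
\bibitem{MN} S. M\"uller and M. Novaes, arXiv:1807.10136.
\bibitem{KKS} S. Kettemann, D. Klakow and U. Smilansky, J. Phys. A \textbf{30} (1997) 3643.
\bibitem{KM} J. P. Keating and S. M\"uller, Proc. R. Soc. A \textbf{463} (2007) 3241.
\bibitem{WHUR} D. Waltner, S. Heusler, J. D. Urbina and K. Richter, \emph{The semiclassical origin of curvature effects in universal spectral statistics}, arXiv:0903.5091.
\bibitem{KS} T. Kottos and U. Smilansky, Ann. Phys. \textbf{274} (1999) 76.
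\bibitem{BHJ} R. Band, J. M. Harrison and C. H. Joyner, arXiv:1205.4214; D. Waltner, S. Gnutzmann, G. Tanner and K. Richter, arXiv:1209.3131.
\bibitem{HH} J. Harrison and T. Hudgins, arXiv:2011.05213 and arXiv:2101.00006.
\bibitem{Tanner} G. Tanner, \emph{The autocorrelation function for spectral determinants of quantum graphs}, arXiv:nlin/0203027.
\bibitem{NZ} S. Nonnenmacher and M. R. Zirnbauer, arXiv:math-ph/0109025.
\bibitem{GA} S. Gnutzmann and A. Altland, arXiv:nlin/0508009.
\bibitem{BG} G. Berkolaiko and S. Gnutzmann, arXiv:2604.12690.
\bibitem{MO} A. Maltsev and M. Osman, arXiv:2607.02356.
\bibitem{HHW} Y. He, J. Huang and X. Wang, arXiv:2610.08127; OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint (2026), github.com/openai/math.
\bibitem{HSW} J. M. Harrison, U. Smilansky and B. Winn, J. Phys. A \textbf{40} (2007) 14181.
\bibitem{RMT} A. V. Andreev and B. D. Simons, Phys. Rev. Lett. \textbf{75} (1995) 2304; E. Br\'ezin and S. Hikami, Commun. Math. Phys. \textbf{214} (2000) 111 and \textbf{223} (2001) 363; P. Desrosiers and D.-Z. Liu, Constr. Approx. \textbf{39} (2014) 273.
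\bibitem{KSn} J. P. Keating and N. C. Snaith, Commun. Math. Phys. \textbf{214} (2000) 57.
\bibitem{BIZ} D. Bessis, C. Itzykson and J.-B. Zuber, Adv. Appl. Math. \textbf{1} (1980) 109; see also O. Evnin and W. Horinouchi, arXiv:2403.04242.
\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris, arXiv:1306.2410.
\bibitem{CL} E. A. Carlen and E. H. Lieb, arXiv:0808.1060.
\bibitem{CLL} E. A. Carlen, E. H. Lieb and M. Loss, J. Geom. Anal. \textbf{14} (2004) 487.
\bibitem{Araki} H. Araki, Publ. Res. Inst. Math. Sci. \textbf{6} (1970/71) 385.
\bibitem{Janson} S. Janson, Combin. Probab. Comput. \textbf{4} (1995) 369, Theorem 1 and the factorial moment form of its hypothesis (A2); R. W. Robinson and N. C. Wormald, Random Struct. Algorithms \textbf{3} (1992) 117.
\bibitem{Afanasiev} I. Afanasiev, arXiv:1508.06623.
\end{thebibliography}

\end{document}
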